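\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Zoll magnetic systems on closed surfaces]{Zoll magnetic systems on closed surfaces:\\ local moduli and explicit formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

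\begin{abstract}
We prove that the Zoll magnetic systems on a closed oriented surface of any genus form a tame Fr\'echet manifold. Near any one of them they are parametrized, in a one-to-one way, by the conformal structure, the total flux, the action and one function on the space of orbits. Every infinitesimal Zoll deformation is tangent to a curve of Zoll systems. This removes from a theorem of Asselle, Benedetti and Berti the symmetry, the restriction to the torus and the closeness to constant curvature. In their integrable setting we give an explicit formula for all Zoll systems, and deduce that these form a contractible space. We also show that every Riemannian metric is a limit of conformal metrics which carry a Zoll magnetic field. The key step is to invert the linearized problem by means of the fibrewise Hilbert transform, which reduces it to an elliptic operator obeying a maximum principle.
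\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Sigma$ be a closed, connected, oriented surface. By a \emph{magnetic system} we mean a pair $m=(g,\Omega)$ formed by a Riemannian metric and a two-form on $\Sigma$. We write $\Omega=f\mu_g$, where $\mu_g$ is the area form. The \emph{magnetic geodesics} of $m$ are the unit-speed solutions of
\[
\nabla_t\dot\gamma=-f(\gamma)\,\jmath\dot\gamma ,
\]
where $\jmath$ is the rotation by $\pi/2$. Their velocity vectors foliate the unit tangent bundle $S\Sigma$. This paper describes the systems for which the foliation is a circle bundle.

\begin{dfn}{\bf (Zoll magnetic system)}
The system $m$ is \emph{Zoll} if the lifted magnetic geodesics are the orbits of a smooth free circle action on $S\Sigma$. We denote by $\cZ$ the set of Zoll systems, with the $C^\infty$ topology.
\end{dfn}

The trivial examples have constant Gaussian curvature $K$ and constant $f$, with $K+f^2>0$. For $\Omega=0$ one finds the Zoll metrics on the sphere. Guillemin \cite{Gui} proved that every infinitesimal Zoll deformation of the round metric is tangent to a curve of Zoll metrics. His Nash--Moser method was extended to minimal hypersurfaces in \cite{AMN}, and a twistor approach is due to LeBrun and Mason \cite{LM}.

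The first non-trivial magnetic examples, on certain flat tori, were found by Asselle and Benedetti \cite{AB}. Asselle, Benedetti and Berti \cite{ABB} then proved the analogue of Guillemin's theorem for rotationally symmetric deformations of the trivial systems on the torus. The strongest earlier result known to us is due to Bohr and Paternain \cite{BP}. Using holomorphic discs in ruled surfaces, they construct Zoll systems near every trivial one, in every genus, depending on a closed one-form and a real parameter. They expect, but leave open, that their family contains all Zoll systems close to the trivial one.

\medskip
{\bf Infinitesimal Zoll deformations.} Let $m$ be Zoll, let $h$ be a symmetric two-tensor and $\sigma$ a two-form. We call $(h,\sigma)$ an \emph{infinitesimal Zoll deformation} of $m$ if
\begin{equation}\label{inf}
\frac{\dd}{\dd r}\int_{\gamma_r}\tfrac12h(\dot\gamma_r,\dot\gamma_r)\,\dd s+\int_{\gamma_r}\sigma(\partial_r\gamma_r,\dot\gamma_r)\,\dd s=0
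\end{equation}
for every smooth family $\gamma_r$ of prime closed magnetic geodesics. This says that all orbits have the same action to first order. For symmetric deformations of a trivial system on the torus, \eqref{inf} defines the space $V_{A_*}$ of \cite{ABB}.

\medskip
{\bf Integrable magnetic systems on the two-torus.} Let $\T=\R/2\pi\Z$ and let $\langle\cdot\rangle$ denote the average. As in \cite{ABB}, a symmetric system is written
\[
g=\dd x^2+A(x)^2\dd y^2,\qquad \Omega=B'(x)\,\dd x\wedge \dd y,\qquad x\in\T,\quad A>0 .
\]
A Zoll system on the torus has non-zero flux and contractible orbits (Lemma \ref{lem:top}). So the period of $y$ plays no role, and after rescaling we may assume $B(x+2\pi)=B(x)+2\pi$ and $B(0)=0$. We call such a pair $(A,B)$ \emph{normalized}.

Let $\rho\in C^\infty(\T,\R)$ have average $1$; it may change sign. For $s\in\T$ and $r\ge0$ put
\begin{equation}\label{v}
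v(s,r):=\frac1\pi\iint_{\xi^2+\eta^2\le r^2}\rho(s+\xi)\,\dd\xi\,\dd\eta,\qquad
c_*(\rho):=\max\{v(s,r): v_r\le|v_s|\}.
\end{equation}
We shall see that $0\le c_*(\rho)<\infty$, and that $c_*(\rho)=0$ if $\rho>0$.

\medskip
{\bf Main results.} Given a metric $g_0$, every metric can be written uniquely as $g_0(e^{2u+\mathsf A}\cdot,\cdot)$. Here $u$ is a function, and $\mathsf A$ lies in the space $\mathcal T$ of symmetric trace-free endomorphisms of $T\Sigma$ and records the conformal structure.

\begin{thm}\label{thm:main}{\bf (The manifold of Zoll magnetic systems)}
Let $m_0$ be any Zoll magnetic system on $\Sigma$, and let $O$ be its space of orbits. There are a neighborhood $\cU$ of $m_0$ and a smooth tame map
\[
\Theta\colon\cU\to\mathcal T\times\R\times\R\times C^\infty(O)/\R
\]
which sends $\cZ\cap\cU$ bijectively onto an open set, with smooth tame inverse. The first three components of $\Theta$ are the conformal structure, the total flux and the action. In particular $\cZ$ is a tame Fr\'echet manifold.

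A pair $(h,\sigma)$ is the velocity at $m_0$ of a smooth curve of Zoll systems if and only if it is an infinitesimal Zoll deformation of $m_0$.
\end{thm}

\begin{thm}\label{thm:int}{\bf (All integrable Zoll systems)}
Let $\rho\in C^\infty(\T,\R)$ have average $1$ and let $c>c_*(\rho)$. The level set $\{v=c\}$ is a smooth graph over $s\in\T$. Parametrize it as $(s,r)=(B(x),A(x))$, $x\in\T$, by requiring $B(0)=0$ and
\begin{equation}\label{dx}
\dd x=\kappa\,(v_r\,\dd s+v_s\,\dd r),
\end{equation}
where the constant $\kappa>0$ makes the period of $x$ equal to $2\pi$. Then $(A,B)$ is Zoll.

The map $(\rho,c)\mapsto(A,B)$ is a homeomorphism from the open set $\{c>c_*(\rho)\}$ onto the set of \emph{all} normalized Zoll pairs, which is therefore contractible. Its inverse is
\begin{equation}\label{inverse}
c=\frac{\langle A\rangle}{\langle 1/A\rangle},\qquad
\widehat\rho(k)=-\frac{\pi k}{2}\,\frac{\langle Y_1(kA)e^{-ikB}\rangle}{\langle 1/A\rangle}\quad(k\ge1),
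\end{equation}
where $Y_1$ is the Bessel function of the second kind.
\end{thm}

\begin{thm}\label{thm:dense}{\bf (Density of the metrics of Zoll systems)}
Let $g$ be any metric on $\Sigma$. There is a smooth family $(g_\eps,\Omega_\eps)$, $|\eps|<\eps_0$, with $g_\eps$ conformal to $g$ and $\Omega_0=\mu_g$, such that $(g_\eps,\Omega_\eps/\eps)$ is Zoll for $0<\eps<\eps_0$, and $g_\eps-g$ vanishes to infinite order at $\eps=0$.
\end{thm}

We add some comments.
\begin{enumerate}
\item {\bf (Comparison with \cite{BP})} Theorem \ref{thm:main} applies at every Zoll system, accounts for every nearby Zoll system exactly once, and identifies the tangent space. Since the conformal automorphisms form a finite-dimensional group, every Zoll system has an infinite-dimensional family of non-trivial Zoll deformations. Theorems \ref{thm:int} and \ref{thm:dense} provide base points far from the trivial ones.
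\item {\bf (Comparison with \cite{AB,ABB})} Theorem \ref{thm:int} is global and needs no Nash--Moser iteration. It answers, for the torus, the question in \cite{AB} about explicit symmetric examples with non-flat metric. At $(\rho,c)=(1,A_*^2)$, a variation $\dot\rho$ changes the $k$-th Fourier coefficients of $(A,B)$, $k\ne0$, by $k^{-1}\widehat{\dot\rho}(k)\,(-J_1(kA_*),\,iJ_1'(kA_*))$. Varying also $c$ and adding constants to $B$, one obtains all of $V_{A_*}$. So the curves in the main theorem of \cite{ABB} can be taken to be straight lines in $(\rho,c)$.
\item {\bf (What is not proved)} Without symmetry our description is local, and we do not know whether $\cZ$ is connected. We do not identify our chart with the map of \cite{BP}. It is asked in \cite{AB} whether \emph{every} metric carries a Zoll magnetic field. Theorem \ref{thm:dense} gives this only up to an error $O(\eps^\infty)$ in the metric.
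\end{enumerate}

\medskip
{\bf The action functional $S$ and the coordinate $Q$.} For $m$ near $m_0$, a Lyapunov--Schmidt reduction in the spirit of \cite{Bot,AMN} deforms each orbit $q\in O$ into a closed curve. Let $S(m)(q)$ be the action of this curve, and $Q(m)(q)$ a weighted mean of its normal displacement. The system $m$ is Zoll exactly when $S(m)$ is constant, and $Q$ modulo constants is the last component of $\Theta$. The analytic core of Theorem \ref{thm:main} is the following statement.

\begin{thm}\label{thm:ri}{\bf (Inverse of the linearized operator)}
Let $L(m)$ be the differential of $(S,Q)$, with values in $C^\infty(O)\times C^\infty(O)/\R$, restricted to the variations $(2ug,\dd\nu)$, where $u$ is a function and $\nu$ a one-form. For $m$ near $m_0$ there are smooth tame maps $R(m)k$, linear in $k$, and $\mathcal B(m)\{k',k\}$, bilinear and vanishing for constant $k'$, such that
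\[
L(m)R(m)k=k+\mathcal B(m)\{S(m),k\}.
\]
If $m$ is Zoll, then $R(m)$ is a two-sided inverse of $L(m)$.
\end{thm}

{\bf Ideas of proof.} The operator $\dd S$ is a ray transform with conjugate points. The main difficulty in \cite{ABB} is that $\dd S\circ\dd S^*$ is not pseudo-differential. We never form this operator. The commutator of the flow with the fibrewise Hilbert transform takes values in the functions $u+\nu(v)$, as observed by Pestov and Uhlmann \cite{PU}. We use this fact twice, and reduce the construction of $R(m)$ to the inversion of a first-order elliptic operator $\Lambda$ on $O$ and of its adjoint. The operator $\Lambda$ has a maximum principle, which replaces the information on zeros of Bessel functions used in \cite{ABB}. Injectivity of $L(m)$ follows from the magnetic Pestov identity \cite{DP}, because all orbits have Morse index one.

Theorems \ref{thm:int} and \ref{thm:dense} were suggested by the twistor picture of \cite{LM,BP}, although the proofs do not use it. The first rests on the Euler--Poisson--Darboux equation satisfied by $v$. The second uses the mean value discs of Hele-Shaw flow \cite{HS}, whose link with holomorphic discs appears in \cite{RW}.

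\medskip
{\bf Structure of the paper.} Section \ref{s2} collects the tools. Section \ref{s3} constructs $S$ and $Q$, Section \ref{s4} linearizes them, and Section \ref{s5} proves Theorem \ref{thm:ri}. Sections \ref{s6}, \ref{s7} and \ref{s8} prove the three main theorems.

\medskip
{\bf Notation.} We write $\|\cdot\|_s$ for Sobolev norms, $|\cdot|_s$ for $C^s$ norms, and $[m]_s:=1+|m-m_0|_s$. The integer $d$ is a loss of derivatives independent of $s$, and $\cU$ is a neighborhood of $m_0$ bounded in $C^d$. We enlarge $d$ and shrink $\cU$ finitely many times.

\section{Functional setting}\label{s2}

{\bf Tame maps.} We use the language of \cite{Ham}. Non-linear differential operators, composition, inversion of diffeomorphisms and integration along compact fibres are smooth tame. If the inverses of a smooth tame family of linear isomorphisms satisfy tame estimates, then they are continuous by the resolvent identity, and hence smooth tame by \cite[Theorem II.3.1.1]{Ham}.

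\begin{thm}\label{thm:NM}{\bf (Nash--Moser with quadratic error, \cite[Theorem III.3.3.1]{Ham})}
Let $\fF(x,\lambda)$ be a smooth tame map from an open subset $U$ of a product of tame spaces to a tame space, with $\fF(x_0,\lambda_0)=0$. Suppose that on $U$
\[
\partial_x\fF(x,\lambda)\,R(x,\lambda)k=k+\mathcal B(x,\lambda)\{\fF(x,\lambda),k\},
\]
with $R,\mathcal B$ smooth tame, and respectively linear and bilinear. Then there is a smooth tame map $x(\lambda)$, defined near $\lambda_0$, with $(x(\lambda),\lambda)\in U$ and $\fF(x(\lambda),\lambda)=0$.
\end{thm}

{\bf The unit tangent bundle.} Let $p\colon S\Sigma\to\Sigma$ be the projection, $X$ the geodesic vector field, $V$ the generator of the rotations $e^{i\theta}$, and $H=[V,X]$. Then $[V,H]=-X$ and $[X,H]=KV$. The forms $\alpha=g(v,\dd p\,\cdot)$ and $\beta=g(\jmath v,\dd p\,\cdot)$ satisfy $\iota_V\dd\alpha=\beta$ and $\iota_V\dd\beta=-\alpha$. The volume form $\vol=\alpha\wedge\dd\alpha$ is preserved by $X,H,V$, and $\vol(X,V,H)=1$. The magnetic flow is generated by $F=X-fV$, which preserves $\vol$ and spans the kernel of
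\[
\omega:=\dd\alpha+p^*\Omega=\iota_F\vol .
\]
With $\K:=K+f^2+Hf$ one has
\begin{equation}\label{comm}
[V,F]=H,\qquad [F,H]=\K V+fF .
\end{equation}
Expand functions in vertical Fourier modes, $Va_k=ika_k$. The Hilbert transform is $\cH a_k=-i\,\mathrm{sgn}(k)\,a_k$. The operator $|V|:=\cH V$ multiplies $a_k$ by $|k|$, so
\begin{equation}\label{absV}
|V|a(z)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_\T\frac{a(z)-a(e^{i\theta}z)}{1-\cos\theta}\,\dd\theta .
\end{equation}
The real functions with only the modes $-1,0,1$ are those of the form $b=u+\nu(v)$. Let $\bar f$ be the average of $f$, and put $\bar K:=\bar f^2+2\pi\chi(\Sigma)/\mathrm{area}(g)$.

\begin{lem}\label{lem:id}{\bf (Three identities)}
Let $\cD:=FV-H-f$.
\begin{enumerate}
\item $(F^2+\K)V=\cD F$, and $\cD(u+\nu(v))=\star\dd\nu-Hu-fu$.
\item If $Fa=u+\nu(v)$, $c\in\R$ and $n=Va+c$, then
\[
\int_{S\Sigma}\big((Fn)^2-\K n^2\big)\vol=-\|u-c(f-\bar f)\|_{L^2(S\Sigma)}^2-c^2\bar K\,\vol(S\Sigma).
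\]
\item $[\cH,F]$ maps real functions to functions of the form $u+\nu(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply $F$ to $FV=VF-H$ and use \eqref{comm}. For $b=u+\nu(v)$ we have $FVb=(\nabla_v\nu)(\jmath v)+f\nu(v)$ and $Hb=Hu+(\nabla_{\jmath v}\nu)(v)$, which gives $\cD b$.

(2) Put $b=Fa$. Integration by parts gives
\[
\int Va\,FVb=-\|Vb\|^2+\int Ha\,Vb,\qquad
\int(Ha\,Vb-Va\,Hb)=\int b\,Xa=\|b\|^2+\int fb\,Va .
\]
Hence $\int Va\,\cD b=\|b\|^2-\|Vb\|^2=\|u\|^2$. By (1), also $\int\K\,Va=\int\cD b=-\int fu$. So the left side equals $-\|u\|^2+2c\int fu-c^2\int(K+f^2)$. Now use $\int u=\int Fa=0$ and Gauss--Bonnet.

(3) The operator $X$ shifts modes by $\pm1$, and $fV$ preserves them.
\end{proof}

{\bf Zoll systems.} Let $m$ be Zoll, with quotient map $\pi\colon S\Sigma\to O$. Write $\cI a$ for the integral of $a$ over the orbits with respect to arc length, and $\tilde w=w\circ\pi$. We have $\omega=\pi^*\omega_O$ for an area form $\omega_O$, and $\int a\,\vol=\int_O(\cI a)\,\omega_O$. For $\xi\in T_qO$ we denote by $\tilde\xi$ any lift of $\xi$ along the orbit $q$.

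\begin{lem}\label{lem:top}{\bf (Properties of Zoll systems)}
\begin{enumerate}
\item $\bar K>0$.
\item The magnetic geodesics are null-homologous in $\Sigma$.
\item There is a tame linear map $\cP$ from two-forms on $\Sigma$ to $C^\infty(O)$ such that $\dd(\cP\sigma)(\xi)=\cI(\sigma(\dd p\,\tilde\xi,v))$ and $\cP(\dd\nu)=\cI(\nu(v))$.
\item Along an orbit $q$, the vector $\dd\pi(V)\in T_qO$ turns around the origin exactly once, with non-zero angular speed.
\item On the orbit $q$, the operator $-(F^2+\K)$ has the two-dimensional kernel $\cJ_q=\{\beta(\tilde\xi):\xi\in T_qO\}$ and exactly one negative eigenvalue.
\end{enumerate}
\end{lem}

\begin{proof}
(1) is proved in \cite{BK}; see also \cite[Section 1]{AB}.

(2) If $\nu$ is closed, then $\cI(\nu(v))$ is constant on $O$. Its integral is $\int\nu(v)\,\vol=0$.

(3) By (2), $\cP$ is well defined on exact forms. It remains to see that the one-form prescribed for $\sigma=\mu_g$ is exact. Its period over a loop in $O$ is the integral of $\mu_g$ over the torus swept out by the orbits. If $\chi(\Sigma)\ne0$, this vanishes because $p^*\mu_g$ is exact. If $\Sigma$ is a torus, the orbits are contractible, so the swept torus has degree zero.

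(4) By \eqref{comm} the derivative of $\dd\pi(V)$ along the orbit is $-\dd\pi(H)$, which is independent of $\dd\pi(V)$. So the direction of $\dd\pi(V)$ defines a fibrewise covering $S\Sigma\to SO$, of some degree $k\ge1$. If $\chi(\Sigma)\ne0$, computing $H_1(S\Sigma;\Z)$ from the two fibrations shows that $\chi(O)=\chi(\Sigma)$ and that $\pi$ has Euler number $\pm\chi(\Sigma)$. The Euler number of $SO$ is $\pm k$ times that of $\pi$, so $k=1$.

If $\Sigma$ is a torus, so is $O$. The covering pulls the canonical contact structure of $SO$ back to $\mathrm{span}(F,V)=\ker\beta$, which is the canonical one of $S\Sigma$. Both are isomorphic to $\zeta_1$, where $\zeta_k=\ker(\cos k\varphi\,\dd x+\sin k\varphi\,\dd y)$ on $\T^3$. Consider the covering $N'$ of $SO$ given by the subgroup $k\pi_1(SO)\subset\pi_1(S\Sigma)$. It carries $\zeta_k$. This subgroup contains the class of the orbits, which is primitive in $\pi_1(S\Sigma)$ and so, by (2), generates $\ker p_*$. Hence $N'$ is the unit tangent bundle of a finite cover of $\Sigma$, and it carries $\zeta_1$. The structures $\zeta_k$ are pairwise non-isomorphic \cite{Gir,Kan}, so $k=1$.

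(5) By Lemma \ref{lem:id}(1) the functions $V\tilde w$ lie in the kernel. If $\dd w=\omega_O(\cdot,\xi)$, then $V\tilde w=\omega(V,\tilde\xi)=\beta(\tilde\xi)$. By (4) these functions form a two-dimensional space, and its non-zero elements have exactly two zeros. Sturm's oscillation theorem for periodic problems gives the claim.
\end{proof}

\section{The non-linear operators $S$ and $Q$}\label{s3}

Fix a Zoll system $m_0$ and let $N$ be its unit tangent bundle. The objects $\pi,O,\omega_O,\cJ_q,\cP$ refer to $m_0$, as do $F_0,\K_0,\cI_0$. Let $\Pi$ be the $L^2$-projection onto $\cJ_q$ on each orbit. Let $\psi_0\in C^\infty(N)$ be, on each orbit, the positive ground state of $-(F_0^2+\K_0)$ with $\cI_0\psi_0=1$. It is orthogonal to $\cJ_q$.

For small $y\in C^\infty(N)$ define $c_y(x,v):=\exp_x(y(x,v)\jmath v)$, using $g_0$. On each orbit this is a closed immersed curve, with velocity $\dot c_y=\dd c_y(F_0)$. Its action for $m=(g,\Omega)$ is
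\[
\mathcal A(m,y):=\cI_0\Big(|\dot c_y|_g+\int_0^1\Omega(\partial_\tau c_{\tau y},\dot c_{\tau y})\,\dd\tau\Big)+\cP\Omega\ \in C^\infty(O).
\]
Let $\kappa$ be the geodesic curvature of the curve for $g$, and call $e:=\kappa+f$ its \emph{defect}. Suppose that the curve moves with normal velocity $n$, because $y$ or $q$ varies. By Stokes' theorem the action changes at the rate
\begin{equation}\label{first}
-\int e\,n\,\dd s .
\end{equation}
If in addition $m$ moves in the direction $(2ug,\dd\nu)$, the standard variation formulas for $\kappa$ give
\begin{equation}\label{second}
\dot e=n''+(K+\kappa^2+Hf)\,n+\star\dd\nu-Hu-(f+e)u+n^\top e' .
\end{equation}
Here primes are derivatives in arc length and $n^\top$ is the tangential velocity.

A variation $\dot y$ has normal velocity $n=\varpi\dot y$, where the function $\varpi$ is close to $1$. Thus $\partial_y\mathcal A[\dot y]=\cI_0(E\dot y)$ with $E(m,y):=-e\,\varpi|\dot c_y|_g$. By \eqref{second}, $\partial_yE(m_0,0)=-(F_0^2+\K_0)$. Put
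\[
G(m,y):=(1-\Pi)E(m,y)+\Pi y .
\]

\begin{lem}\label{lem:LS}{\bf (Reduction)}
There is a smooth tame map $y(m)$ on $\cU$ with $y(m_0)=0$ and $G(m,y(m))=0$. On each orbit it is the only solution in a fixed $C^2$ ball. The inverse of $\partial_yG$ is smooth tame.
\end{lem}

\begin{proof}
On each orbit, $\partial_yG(m_0,0)=-(F_0^2+\K_0)+\Pi$ is an isomorphism $C^2\to C^0$. So near $(m_0,0)$ the operator $\partial_yG$ is invertible on each orbit with a uniform bound, and small solutions are unique.

In a local trivialization of $\pi$, the operator $\partial_yG$ acts along the fibres. It is built from $\Pi$ and an ordinary differential operator whose coefficients depend on the two-jet of $(m,y)$. Differentiate $\partial_yG\,\eta=k$ $s$ times and apply the uniform bound to the derivatives of order $s$ of $\eta$, measured in the fibrewise $C^2$ norm. Induction on $s$ and interpolation give
\[
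|\eta|_s\le C_s\big(|k|_s+([m]_{s+2}+|y|_{s+2})|k|_0\big).
\]
So the inverse is smooth tame, and Theorem \ref{thm:NM} applies with $\mathcal B=0$.
\end{proof}

The equation $G=0$ means that $\Pi y=0$ and that $E\in\cJ_q$ on every orbit. We define the smooth tame maps
\[
S(m):=\mathcal A(m,y(m))\in C^\infty(O),\qquad Q(m):=\cI_0(\psi_0\,y(m))\in C^\infty(O)/\R .
\]

From now on $y=y(m)$, and $c_q$ is the curve over $q\in O$. The unit tangent vectors of these curves define a diffeomorphism from $N$ to the unit tangent bundle $S\Sigma$ of $g$. We use it to transport functions, and it turns $\pi$ into a fibration $\pi_m\colon S\Sigma\to O$. The fibres of $\pi_m$ are the orbits of
\[
F_m=F+eV ,
\]
where $F$ is the magnetic vector field of $m$. We write $\cI$ for integration over these fibres with respect to $g$-length, and $\tilde w=w\circ\pi_m$. For $\xi\in T_qO$ let $n_\xi=\beta(\tilde\xi)$ be the normal velocity of the family $c_q$, where $\tilde\xi$ is a $\pi_m$-lift. The isometry $e^{-u-\mathsf A/2}$ identifies $N$ with $S\Sigma$ in a way that makes $V$ and $\cH$ independent of $m$. In this identification all the objects above are smooth tame in $m$.

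\begin{lem}\label{lem:zoll}{\bf (Zoll criterion)}
We have $e=\mathcal E(m)[S(m)]$, where $\mathcal E$ is a smooth tame family of linear maps vanishing on constants. A system $m\in\cU$ is Zoll if and only if $S(m)$ is constant.
\end{lem}

\begin{proof}
By \eqref{first}, the differential of the function $S(m)$ at $q$ is $\xi\mapsto\cI_0(E\,n_\xi/\varpi)$. For $m=m_0$ the functions $n_\xi/\varpi$ fill $\cJ_q$. So for $m\in\cU$ this is a non-degenerate pairing between $E\in\cJ_q$ and $\xi$. This gives the first claim, and shows that $c_q$ is a magnetic geodesic exactly when $q$ is critical for $S(m)$. If $S(m)$ is constant, then $F=F_m$ and $m$ is Zoll.

Conversely, let $m$ be Zoll. The critical set of $S(m)$ is closed and non-empty, and we show that it is open. Let $q$ be critical. The lift of $c_q$ is an orbit traversed once, so the magnetic geodesics near $c_q$ form a smooth two-parameter family of closed curves. They are normal graphs over every orbit $q'$ near $q$. Their derivatives in the two parameters span the kernel of $\partial_yE$ over $q$. Since $\partial_yG$ is invertible, $\Pi$ maps this kernel isomorphically onto $\cJ_q$. By the implicit function theorem, for $q'$ near $q$ some member of the family satisfies $\Pi y=0$ over $q'$. By uniqueness it is $c_{q'}$, so $q'$ is critical.
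\end{proof}

\section{The linearized operators $\dd S$ and $\dd Q$}\label{s4}

There is a unique $\hat\psi\in\psi_0+\cJ_q$ on each orbit with $\cI_0(\hat\psi\,n_\xi/\varpi)=0$ for all $\xi$. Put $\psi:=\hat\psi/(\varpi|\dot c_y|_g)$. This weight is smooth tame in $m$, equals $\psi_0$ at $m_0$, and is positive on $\cU$. It satisfies
\begin{equation}\label{psi}
\cI(\psi\,n_\xi)=0,\qquad \cI(\psi\,\varpi\eta)=\cI_0(\psi_0\eta)\quad\text{if }\Pi\eta=0 .
\end{equation}

Below, the quantities considered are smooth tame in $m$ and linear in a free variable $w$. We write $a\equiv a'$ if $a-a'=\mathcal B(m)\{e,w\}$ with $\mathcal B$ smooth tame and bilinear. This relation is preserved by smooth tame families of linear operators, and it is an equality when $m$ is Zoll. To $b=u+\nu(v)$ we associate the variation $\delta_b:=(2ug,\dd\nu)$.

\begin{lem}\label{lem:lin}{\bf (The differentials)}
\begin{enumerate}
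\item $\dd S(m)\delta_b=\cI b$. Moreover $\dd S(m_0)(h,\sigma)$ is constant if and only if \eqref{inf} holds.
\item If $Fa\equiv b$, then $\dd S(m)\delta_b\equiv0$ and $\dd Q(m)\delta_b\equiv-\cI(\psi\,Va)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The derivative $\dot y$ of $y(m)$ satisfies $\Pi\dot y=0$, so $\cI_0(E\dot y)=0$. Hence $\dd S=\partial_m\mathcal A$, and both claims follow from Lemma \ref{lem:top}(3) and Stokes' theorem.

(2) First, $\cI b\equiv\cI(F_ma)=0$. Next, \eqref{second} and Lemma \ref{lem:id}(1) give $\dot e\equiv(F^2+\K)n+\cD b$. For $n=-Va$ this is $\equiv0$, again by Lemma \ref{lem:id}(1). Moving within the family $c_q$ changes $e$ by its own derivative, so $(F^2+\K)n_\xi\equiv0$ for a vector field $\xi$ on $O$ depending linearly on $w$. Choose $\xi$ so that $\eta:=(-Va+n_\xi)/\varpi$ satisfies $\Pi\eta=0$. Then $\partial_yG\,\eta+\partial_mG\,\delta_b\equiv0$. Applying $(\partial_yG)^{-1}$ gives $\dot y\equiv\eta$, and \eqref{psi} concludes the proof.
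\end{proof}

Let $\langle\cdot\rangle$ be the average on $O$ for $\omega_O$, and let $\ell:=\cI1$ be the length function. We introduce the operators
\begin{equation}\label{Lambda}
\Lambda w:=\cI(\psi\,|V|\tilde w)+\langle\ell w\rangle,\qquad
\Lambda'w:=\cI\big(|V|(\psi\tilde w)\big)+\langle w\rangle\,\ell .
\end{equation}
At $m_0$ they are formally adjoint to each other.

\begin{lem}\label{lem:two}{\bf (Two families of variations)}
There are variations $\delta'(m)w$ and $\delta''(m)w$ of the form $\delta_b$, smooth tame and linear in $w\in C^\infty(O)$, such that
\[
\dd S\,\delta'w\equiv\Lambda'w,\qquad \dd S\,\delta''w\equiv0,\qquad \dd Q\,\delta''w\equiv\Lambda w\ \ \text{in }C^\infty(O)/\R .
\]
\end{lem}

\begin{proof}
For $\delta''$ take $b=[\cH,F]\tilde w$, which is admissible by Lemma \ref{lem:id}(3). Since $F\tilde w=-eV\tilde w\equiv0$, we have $b\equiv F(-\cH\tilde w)$. Now apply Lemma \ref{lem:lin}(2).

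For $\delta'$, write $\pi_m^*\omega_O=j\,\iota_{F_m}\vol$ with $j>0$. This form is closed, so $F_mj=-jVe$. Moreover
\[
\int a\,\vol=\int_O\cI(a/j)\,\omega_O,\qquad V\tilde w=j\,n_\xi\quad\text{if }\dd w=\omega_O(\cdot,\xi).
\]
By \eqref{psi} we get, for all $w,w_1\in C^\infty(O)$,
\[
\int\tilde w_1\,V(\psi\tilde w)\,\vol=-\int_Ow\,\cI(\psi\,V\tilde w_1/j)\,\omega_O=0 .
\]
Thus $\cI(V(\psi\tilde w)/j)=0$. Let $a_1$ solve $F_ma_1=V(\psi\tilde w)/j$ with $\cI a_1=0$. Then $a=ja_1$ satisfies $Fa\equiv V(\psi\tilde w)$. Take $b=[\cH,F]a+\langle w\rangle$. Since $\cI(F\cH a)\equiv0$, we obtain $\cI b\equiv\cI(\cH Fa)+\langle w\rangle\ell\equiv\Lambda'w$.
\end{proof}

\begin{lem}\label{lem:inj}{\bf (Injectivity)}
If $m\in\cU$ is Zoll, then $L(m)$ is injective.
\end{lem}

\begin{proof}
On each orbit consider the quadratic form
\[
\mathfrak q(n):=\cI\big((Fn)^2-\K n^2\big)+C\,\big(\cI(\psi n)\big)^2 .
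\]
By Lemma \ref{lem:top}(5) we can fix $C$ so that at $m_0$ it is non-negative with kernel $\cJ_q$. Its third eigenvalue is then positive, and stays positive on $\cU$. For Zoll $m$ the functions $n_\xi$ solve $(F^2+\K)n=0$, so by \eqref{psi} they lie in the kernel of $\mathfrak q$. Hence $\mathfrak q\ge0$, with equality only on these functions.

Suppose $L(m)\delta_b=0$. Then $\cI b=0$, so $b=Fa$ for a smooth $a$. By Lemma \ref{lem:lin}(2), $\cI(\psi Va)=-c$ is constant. For $n=Va+c$ we have $\cI(\psi n)=c(\cI\psi-1)$. Integrate $\mathfrak q(n)$ over $O$, with the area form induced by $m$. Lemma \ref{lem:id}(2) gives
\[
0\le\int_O\mathfrak q(n)=-\|u-c(f-\bar f)\|^2-c^2\Big(\bar K\,\vol(S\Sigma)-C\int_O(\cI\psi-1)^2\Big).
\]
At $m_0$ we have $\cI\psi=1$ and $\bar K>0$, so the last bracket is positive on $\cU$. Therefore $c=0$, $u=0$ and $\mathfrak q(Va)=0$ on every orbit. Finally $\star\dd\nu=\cD b=(F^2+\K)Va=0$.
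\end{proof}

\section{Invertibility of $\Lambda$ and proof of Theorem \ref{thm:ri}}\label{s5}

\begin{prop}\label{prop:key}{\bf (Inverses of $\Lambda$ and $\Lambda'$)}
For $m\in\cU$ the operators $M=\Lambda$ and $M=\Lambda'$ are bijections of $C^\infty(O)$, and for all integers $s\ge0$
\begin{equation}\label{tame}
\|w\|_{s+1}\le C_s\big(\|Mw\|_s+[m]_{s+d}\|Mw\|_0\big).
\end{equation}
Hence their inverses are smooth tame.
\end{prop}

\noindent{\sc Proof of Theorem \ref{thm:ri}.} Given $k=(k_1,k_2)$, represent classes modulo constants by functions of average zero and put
\[
\delta_1:=\delta'(\Lambda')^{-1}k_1,\qquad R(m)k:=\delta_1+\delta''\Lambda^{-1}(k_2-\dd Q\,\delta_1).
\]
By Lemma \ref{lem:two}, $L(m)R(m)k\equiv k$. By Lemma \ref{lem:zoll} the error has the required form. If $m$ is Zoll the error vanishes, and $R(m)$ is also a left inverse by Lemma \ref{lem:inj}. \qed

\medskip
\noindent{\sc Proof of Proposition \ref{prop:key}.} Let $\Phi(z,\theta):=\pi_m(e^{i\theta}z)$. By \eqref{absV}, $M$ is the sum of a multiplication operator, an operator of rank one, and the operator whose value at $q$ is
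\begin{equation}\label{jump}
\int_{\pi_m^{-1}(q)}\mathrm{p.v.}\!\int_\T a(z,\theta)\,\frac{w(q)-w(\Phi(z,\theta))}{1-\cos\theta}\,\dd\theta\,\dd s .
\end{equation}
Here $2\pi a=\psi(z)$ for $\Lambda$ and $2\pi a=\psi(e^{i\theta}z)$ for $\Lambda'$. Fix a cut-off function of $\theta$ which equals $1$ near $0$ and has small support. Let $P$ be \eqref{jump} with this cut-off inserted, and let $P_0:=M-P$.

\smallskip
{\bf Step 1: Estimates of $P_0$.} The integrals in $P_0$ are not singular. Each $\Phi(\cdot,\theta)$ is a submersion, so composition with it is bounded on $L^2$, uniformly in $m$ and $\theta$. The chain rule and interpolation give
\begin{equation}\label{P0}
\|P_0w\|_s\le C_s\big(\|w\|_s+[m]_{s+d}\|w\|_0\big),\qquad
\|(P_0(m)-P_0(m_0))w\|_0\le C|m-m_0|_d\|w\|_1 .
\end{equation}

{\bf Step 2: The symbol of $P$.} Work in a chart of $O$, and let $t\in\T$ be a coordinate on the fibres. Write $\Phi=q+\theta\Psi(q,t,\theta)$, so that $\Psi(q,t,0)=\dd\pi_m(V)$. The conclusion of Lemma \ref{lem:top}(4) persists on $\cU$. So for small $\theta$ we may replace $(\theta,t)$ by the coordinates $r=\theta|\Psi|\in\R$ and $\vartheta=\Psi/|\Psi|\in S^1$. Then
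\[
Pw(q)=P_kw(q):=\int_{S^1}\mathrm{p.v.}\!\int_\R k(q,r,\vartheta)\,\frac{w(q)-w(q+r\vartheta)}{r^2}\,\dd r\,\dd\vartheta .
\]
The function $k$ is smooth, supported in a small interval in $r$, positive for $r=0$, and smooth tame in $m$. The principal value is unchanged, since $r(-\theta)/r(\theta)\to-1$ at fixed $\vartheta$. The operator $P_k$ has the symbol
\[
\sigma(q,\xi)=\int_{S^1}h(q,\vartheta,\vartheta\cdot\xi)\,\dd\vartheta,\qquad
h(q,\vartheta,\tau):=\mathrm{p.v.}\!\int_\R k\,\frac{1-e^{ir\tau}}{r^2}\,\dd r .
\]
The function $\partial_\tau^2h=\int ke^{ir\tau}\dd r$ is Schwartz in $\tau$, and $\partial_\tau h\to\pm\pi k(q,0,\vartheta)$ as $\tau\to\pm\infty$. Hence $h=\pi k(q,0,\vartheta)|\tau|+O(1)$, and all derivatives of $h$ by $\partial_q$, $\partial_\vartheta$ and $\tau\partial_\tau$ are $O(1+|\tau|)$. The radial field $\xi\cdot\partial_\xi$ and the angular field act on $\sigma$ by replacing $h$ with $\tau\partial_\tau h$ and $\partial_\vartheta h$. So $\sigma\in S^1_{1,0}$, each seminorm is bounded by finitely many derivatives of $k$, and
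\[
\sigma(q,\xi)=\pi\int_{S^1}k(q,0,\vartheta)\,|\vartheta\cdot\xi|\,\dd\vartheta+O(1).
\]
Thus $P$ is elliptic of order one and index zero. The $H^1\to L^2$ norm of $P_k$ is at most $C|k|_{d_0}$ for a fixed $d_0$, and $P$ is continuous in $m$ in this norm.

\smallskip
{\bf Step 3: Invertibility.} By Steps 1 and 2, $M\colon H^1\to L^2$ is Fredholm of index zero and norm-continuous at $m_0$. Also $w$ is smooth whenever $Mw$ is.

Let $m=m_0$ and $\Lambda w=0$. Then \eqref{jump} is equal to the constant $-\langle\ell w\rangle$. It is non-negative at a maximum of $w$ and non-positive at a minimum, so it vanishes. At a maximum point $q$ this forces $w\circ\Phi=w(q)$ on $\pi^{-1}(q)\times\T$. By Step 2 the image of this set under $\Phi$ contains a neighborhood of $q$. So the set of maximum points is open, $w$ is constant, and $\langle\ell w\rangle=0$ gives $w=0$.

Hence $\Lambda$ is invertible at $m_0$, and so is its adjoint $\Lambda'$. By continuity both are invertible on $\cU$, with
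\begin{equation}\label{low}
\|w\|_1\le C\|Mw\|_0 .
\end{equation}

{\bf Step 4: Tame estimates.} By ellipticity and continuity, $\|w\|_1\le C(\|Pw\|_0+\|w\|_0)$ uniformly on $\cU$. Apply this to $\zeta\partial^\gamma w$, where $\zeta$ runs through a partition of unity subordinate to charts and $|\gamma|\le s$, with $s\ge1$. The commutator $[P,\zeta]$ is uniformly bounded on $L^2$, and $[\partial_{q_i},P_k]=P_{\partial_{q_i}k}$. Therefore
\[
\|w\|_{s+1}\le C_s\Big(\|Pw\|_s+\sum_{0\le i<s}[m]_{d+s-i}\|w\|_{i+1}\Big).
\]
By interpolation and Young's inequality, for $0\le i<s$ and any $\eta>0$,
\[
[m]_{d+s-i}\|w\|_{i+1}\le\eta\|w\|_{s+1}+C_{s,\eta}[m]_{d+s}\|w\|_1 .
\]
We replace $P$ by $M$ using \eqref{P0}, and absorb $\|w\|_{s+1}$ on the left by taking $\eta$ small, depending on $s$. Together with \eqref{low} this gives \eqref{tame}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{s6}

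Write $g=g_0(e^{2u+\mathsf A}\cdot,\cdot)$ and $\Omega=\phi\,\mu_{g_0}/\mathrm{area}(g_0)+\sigma$, where $\phi=\int_\Sigma\Omega$ and $\sigma$ is exact. These are tame coordinates, and we take $\cU$ convex in them. Define
\[
\Theta(m):=\big(\mathsf A,\ \phi,\ \langle S(m)\rangle,\ Q(m)\big).
\]
With the unknown $x=(u,\sigma)$ and the parameter $\lambda=(\mathsf A,\phi,a,w)$, put
\[
\fF(x,\lambda):=\big(S(m)-a,\ Q(m)-w\big).
\]
By Lemma \ref{lem:zoll}, $\fF(x,\lambda)=0$ means that $m$ is Zoll and $\Theta(m)=\lambda$. Moreover $\partial_x\fF=L(m)$.

\smallskip
{\bf Uniqueness.} Let $x$ and $x+\delta$ be zeros of $\fF(\cdot,\lambda)$ in $\cU$, and let $m$ correspond to $x$. Since $R(m)$ is a left inverse of $L(m)$, Taylor's formula gives
\[
\delta=-R(m)\int_0^1(1-\tau)\,\partial_x^2\fF(x+\tau\delta,\lambda)[\delta,\delta]\,\dd\tau .
\]
The tame estimates and interpolation yield $|\delta|_0\le C|\delta|_d^2\le C'|\delta|_0|\delta|_{2d}$. If $\cU$ is small in $C^{2d}$, then $\delta=0$. So $\Theta$ is injective on $\cZ\cap\cU$.

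\smallskip
{\bf Existence.} By Theorem \ref{thm:ri} the hypotheses of Theorem \ref{thm:NM} hold, because $\mathcal B\{S(m),k\}=\mathcal B\{S(m)-a,k\}$. We obtain a neighborhood $\mathcal W$ of $\lambda_0=\Theta(m_0)$ and a smooth tame map $\Gamma\colon\mathcal W\to\cZ\cap\cU$ with $\Theta\circ\Gamma=\mathrm{id}$. By uniqueness, $\Gamma$ is the inverse of $\Theta$ on $\cZ\cap\cU\cap\Theta^{-1}(\mathcal W)$. Transition maps between such charts are compositions of smooth tame maps, so $\cZ$ is a tame Fr\'echet manifold.

\smallskip
{\bf The tangent space.} Let $T$ be the space of infinitesimal Zoll deformations of $m_0$. By Lemmata \ref{lem:zoll} and \ref{lem:lin}(1), the velocity at $m_0$ of any smooth curve in $\cZ$ lies in $T$. The map $\dd\Theta(m_0)$ is injective on $T$. Indeed, an element of its kernel has the form $\delta_b$, and $\dd S\,\delta_b$ is a constant with average zero, so Lemma \ref{lem:inj} applies.

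Given $\delta\in T$, the curve $\tau\mapsto\Gamma(\lambda_0+\tau\,\dd\Theta(m_0)\delta)$ lies in $\cZ$. Its velocity belongs to $T$ and has the same image under $\dd\Theta(m_0)$ as $\delta$. Hence it equals $\delta$. \qed

\section{Proof of Theorem \ref{thm:int}}\label{s7}

We start from a criterion contained in \cite{AB} and \cite[Lemma 3.1]{ABB}. We include the proof because we use it far from the flat case.

\begin{lem}\label{lem:crit}{\bf (Zoll pairs)}
A normalized pair is Zoll if and only if $B'>|A'|$ and $\langle J_1(kA)e^{-ikB}\rangle=0$ for all $k\ge1$.
\end{lem}

\begin{proof}
The equations of motion are $\dot x=\cos\varphi$, $\dot y=\sin\varphi/A$ and $\dot\varphi=-(B'+A'\sin\varphi)/A$. A zero of $B'\pm A'$ gives a non-contractible orbit. So a Zoll pair has $B'>|A'|$, by Lemma \ref{lem:top}(2) and the normalization.

Assume this inequality. Then $\dot\varphi<0$, and $x=x(I,\varphi)$ is determined by the first integral $I=B+A\sin\varphi$. During one turn of $\varphi$ the variable $y$ changes by $\Delta(I)=\int_\T\sin\varphi\,\partial_Ix\,\dd\varphi$. Since Zoll orbits are contractible, the pair is Zoll exactly when $\Delta=0$. The substitution $I\mapsto x$ gives $\int_\T\Delta e^{-ikI}\dd I=-2\pi i\int_\T J_1(kA)e^{-ikB}\dd x$ for all $k\in\Z$.
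\end{proof}

The function $v$ in \eqref{v} has the expansion
\begin{equation}\label{vF}
v=r^2+\sum_{k\ne0}\frac{2r}{k}J_1(kr)\,\widehat\rho(k)\,e^{iks}.
\end{equation}
So it solves the Euler--Poisson--Darboux equation
\begin{equation}\label{EPD}
w_{rr}-w_r/r-w_{ss}=0\qquad\text{on }\T\times(0,\infty).
\end{equation}
The Fourier coefficients in $s$ of any real solution of \eqref{EPD} have the form
\[
w_0=a_0r^2-b_0,\qquad w_k=\frac{2r}{k}\big(a_kJ_1(kr)+b_kY_1(kr)\big)\quad(k\ge1).
\]

\begin{lem}\label{lem:green}{\bf (Cauchy data)}
Let $(A,B)$ be normalized with $B'>|A'|$, and let $\Gamma$ be the curve $(s,r)=(B(x),A(x))$. Let $w$ solve \eqref{EPD}, with $w=0$ and $\kappa(w_r\dd s+w_s\dd r)=\dd x$ on $\Gamma$, where $\kappa>0$. Then:
\begin{enumerate}
\item $\langle1/A\rangle=2\kappa a_0$, $\langle A\rangle=2\kappa b_0$, and for $k\ge1$
\[
\langle J_1(kA)e^{-ikB}\rangle=\frac{4\kappa}{\pi k}\,b_k,\qquad
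\langle Y_1(kA)e^{-ikB}\rangle=-\frac{4\kappa}{\pi k}\,a_k ;
\]
\item $w_r>|w_s|$ on and above $\Gamma$, and $w<0$ below $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $u$ also solves \eqref{EPD}, then the form
\[
r^{-1}\big[(uw_r-wu_r)\,\dd s+(uw_s-wu_s)\,\dd r\big]
\]
is closed. Integrating it over $\Gamma$ and over a circle $r=\mathrm{const}$ gives
\[
\int_\T\frac{u(B,A)}{A}\,\dd x=\frac\kappa r\int_\T(uw_r-wu_r)\,\dd s .
\]
Take for $u$ the functions $1$, $r^2$, $rJ_1(kr)e^{-iks}$ and $rY_1(kr)e^{-iks}$. Then use $(zJ_1)'=zJ_0$, $(zY_1)'=zY_0$ and $J_1Y_0-J_0Y_1=2/(\pi z)$.

(2) On $\Gamma$ the data give $(w_r,w_s)=(B',-A')/(\kappa(B'^2-A'^2))$, so $p_\pm:=w_r\pm w_s>0$ there. By \eqref{EPD},
\[
(\partial_r\mp\partial_s)p_\pm=(p_++p_-)/2r .
\]
Suppose $p_+$ or $p_-$ is non-positive somewhere above $\Gamma$, and take such a point with minimal $r$. That function increases along the characteristic from $\Gamma$ to the point, which is a contradiction.

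Below $\Gamma$ put $z=w/\sqrt r$ and $q_\pm=z_r\pm z_s$. Then $q_\pm>0$ on $\Gamma$ and
\[
(\partial_r\mp\partial_s)q_\pm=3z/4r^2 .
\]
Suppose $q_+$ or $q_-$ is non-positive somewhere below $\Gamma$, and take such a point with maximal $r=r_0$. Below $\Gamma$ and for $r>r_0$ we have $z_r>0$, hence $z<0$. So that function decreases along the characteristic from the point up to $\Gamma$, again a contradiction. Therefore $z_r>0$ and $z<0$ everywhere below $\Gamma$.
\end{proof}

{\bf The threshold $c_*$.} By \eqref{vF}, $v_r/2r\to1$ and $v_s/2r\to0$ as $r\to\infty$, uniformly in $s$ and locally uniformly in $\rho$. So the set $\{v_r\le|v_s|\}$ is compact, and it contains the axis $r=0$, where $v=0$. Hence $c_*$ is finite, non-negative and upper semicontinuous. The formula
\[
v_r\pm v_s=\frac r\pi\int_\T\rho(s+r\sin\varphi)(1\pm\sin\varphi)\,\dd\varphi
\]
shows that $c_*(\rho)=0$ for $\rho>0$.

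\smallskip
{\bf From $(\rho,c)$ to a Zoll pair.} Let $c>c_*(\rho)$. Then $v_r>|v_s|$ on $\{v=c\}$. On each line $s=\mathrm{const}$ the function $v$ goes from $0$ to $\infty$ and can cross $c$ only upwards. So the level set is a smooth graph with slope $-v_s/v_r\in(-1,1)$. On it $v_r\dd s+v_s\dd r=v_r^{-1}(v_r^2-v_s^2)\,\dd s$ is positive. Thus \eqref{dx} defines a normalized pair with $B'>|A'|$, which depends continuously on $(\rho,c)$.

Apply Lemma \ref{lem:green}(1) to $w=v-c$, for which $a_0=1$, $b_0=c$, $a_k=\widehat\rho(k)$ and $b_k=0$. By Lemma \ref{lem:crit} the pair is Zoll, and \eqref{inverse} holds. In particular the map is injective.

\smallskip
{\bf From a Zoll pair to $(\rho,c)$.} Let $(A,B)$ be a normalized Zoll pair and put $\kappa=\langle1/A\rangle/2$. Since $B'>|A'|$, the curve $\Gamma$ is spacelike for the linear hyperbolic equation \eqref{EPD}. So the Cauchy problem of Lemma \ref{lem:green} has a smooth solution $w$ on $\T\times(0,\infty)$, which depends continuously on $(A,B)$. By Lemmata \ref{lem:crit} and \ref{lem:green}(1), we have $a_0=1$, $c:=b_0>0$, and $b_k=0$ for $k\ge1$.

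By the Wronskian identity, $a_k$ is a combination of $w_k(1)$ and $w_k'(1)$ with polynomially bounded coefficients. So $a_k=\widehat\rho(k)$ for a smooth real $\rho$ of average $1$, which depends continuously on $(A,B)$, and $w=v-c$. By Lemma \ref{lem:green}(2), the compact set $\{v_r\le|v_s|\}$ lies below $\Gamma$, where $v<c$. Thus $c>c_*(\rho)$, and $(A,B)$ is the image of $(\rho,c)$.

Finally, a partition of unity gives a continuous function $c_1(\rho)>c_*(\rho)$. The set $\{c>c_*(\rho)\}$ deformation retracts onto the graph of $c_1$, which is homeomorphic to an affine space. \qed

\section{Proof of Theorem \ref{thm:dense}}\label{s8}

Give $\Sigma$ the complex structure of $g$, and write $\mu=\mu_g$. A \emph{family of mean value discs} of size $\eps>0$ is a smooth family of holomorphic immersions $D_{x,v}\colon\overline\D\to\Sigma$, indexed by $(x,v)\in S\Sigma$, such that
\[
D_{x,v}(0)=x,\qquad D_{x,v}'(0)=\eps\varrho(x)v,\qquad D_{x,e^{i\theta}v}(\zeta)=D_{x,v}(e^{i\theta}\zeta)
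\]
for a function $\varrho>0$, and such that
\begin{equation}\label{mv}
\int_\D h\,D_{x,v}^*\mu=\pi\eps^2h(0)\qquad\text{for all harmonic }h\in C^\infty(\overline\D).
\end{equation}
We put $c(x,v):=D_{x,v}(1)$.

\begin{lem}\label{lem:mv}{\bf (Mean value discs give Zoll systems)}
There is a two-form $\Omega_\eps$ on $\Sigma$ with
\begin{equation}\label{cmu}
c^*\mu=\eps\,\dd(\beta/\varrho)+p^*\Omega_\eps ,
\end{equation}
and the system $(\varrho^{-2}g,\Omega_\eps/\eps)$ is Zoll.
\end{lem}

\begin{proof}
Vary $(x,v)$ in the direction $\xi$. The variation of $D=D_{x,v}$ is $\dd D(Y)$ for a holomorphic vector field $Y$ on $\overline\D$, and $\mathrm{Re}\,Y(0)=\alpha(\xi)/(\eps\varrho)$. Differentiate \eqref{mv} and note that $Yh$ is harmonic. This gives
\[
\int_{\partial\D}h\,\iota_YD^*\mu=\int_\D(Yh)\,D^*\mu=\pi\eps^2\,(Yh)(0)=\eps^2\int_\T h(e^{i\theta})\,\mathrm{Re}\big(Y(0)e^{-i\theta}\big)\,\dd\theta .
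\]
The boundary values of $h$ are arbitrary, so the two boundary densities agree. At $\theta=0$ this says that $c^*\mu(\xi,V)=\eps\alpha(\xi)/\varrho$. Since $\iota_V\dd\beta=-\alpha$, the closed form $c^*\mu-\eps\,\dd(\beta/\varrho)$ is annihilated by $V$. So it descends to $\Sigma$, which proves \eqref{cmu}.

The map $(x,v)\mapsto(x,\varrho\jmath v)$ identifies $S\Sigma$ with the unit tangent bundle of $\varrho^{-2}g$. By \eqref{cmu}, it pulls the form $\omega$ of $(\varrho^{-2}g,\Omega_\eps/\eps)$ back to $c^*\mu/\eps$. As $\omega$ vanishes nowhere, $c$ is a submersion, and the components of its fibres are the magnetic orbits. By Ehresmann's theorem they form an oriented circle bundle.
\end{proof}

\begin{lem}\label{lem:discs}{\bf (Small discs)}
Families of mean value discs exist for small $\eps>0$. The maps $c$ and $\varrho$ are smooth in $\eps$ across $\eps=0$, where $c=p$ and $\varrho=1$. They also depend smoothly on any additional parameters in the conformal factor of $g$.
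\end{lem}

\begin{proof}
In a holomorphic chart write $\mu=\rho\,\frac i2\dd z\wedge\dd\bar z$, and choose a smooth $U$ with $\partial_{\bar z}U=\rho$. The function $U_{z,\eps}(W):=(U(z+\eps W)-U(z))/\eps$ is smooth also at $\eps=0$. We look for $D=z+\eps W(\zeta)$, where $W\in H^2(\partial\D)$ has only positive Fourier modes and $W'(0)\in e^{i\theta}\R_+$. Here $H^2$ is the Sobolev space. For holomorphic $h$, Stokes' theorem gives
\[
\int_\D h\,D^*\mu=\frac{\eps^2}{2i}\int_{\partial\D}h\,U_{z,\eps}(W)\,W'\,\dd\zeta .
\]
Let $\Pi_-$ be the projection onto negative modes, and suppose $W'$ has no zeros in $\overline\D$. Then \eqref{mv} is equivalent to
\begin{equation}\label{RH}
\Pi_-U_{z,\eps}(W)-\frac{1+it}{W'(0)\,\zeta}=0,\qquad t\in\R .
\end{equation}
Indeed, \eqref{RH} implies $\int_\D D^*\mu=\pi\eps^2(1+it)$, so the auxiliary unknown $t$ must vanish.

For $\eps=0$ we have $\Pi_-U_{z,0}(W)=\rho(z)\overline W$, and \eqref{RH} is solved by $W=e^{i\theta}\rho(z)^{-1/2}\zeta$, $t=0$. At this solution the linearization acts on the modes of order at least $2$ by $\dot W\mapsto\rho\overline{\dot W}$. It sends $(\dot W,\dot t)=(ae^{i\theta}\zeta,\dot t)$, with $a\in\R$, to $e^{-i\theta}(2\rho a-i\sqrt\rho\,\dot t)\zeta^{-1}$. So it is an isomorphism. The implicit function theorem gives a locally unique solution, smooth in $(z,\eps,\theta)$ and in any parameters, with values in $H^2$.

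By uniqueness, changing $\theta$ rotates the variable $\zeta$. Evaluating at $\zeta=1$ then shows that the boundary values of $W$, and hence $W$ itself, are jointly smooth in all variables. Condition \eqref{mv} does not depend on the chart. So for small $\eps$ the local solutions agree on overlaps, by uniqueness again.
\end{proof}

Lemmata \ref{lem:mv} and \ref{lem:discs} give a smooth family $(g_\eps,\Omega_\eps)$ with $g_0=g$ and $\Omega_0=\mu_g$, such that $(g_\eps,\Omega_\eps/\eps)$ is Zoll for small $\eps>0$. To obtain contact of infinite order, apply the construction at size $\eps$ to the metric $e^{2\phi_\eps}g$, where $\phi_\eps$ is a smooth family with $\phi_0=0$. Write the resulting metric as $e^{2u_\eps}g$.

At size zero the construction returns the metric it is given, and it is smooth in parameters. Hence adding $\eps^n\chi_\eps$ to $\phi_\eps$, for a smooth family $\chi_\eps$ and $n\ge1$, changes $u_\eps$ by $\eps^n\chi_0+O(\eps^{n+1})$. We can therefore choose the Taylor coefficients of $\phi_\eps$ one after another so that all those of $u_\eps$ vanish. Borel's lemma provides a smooth family $\phi_\eps$ with these coefficients. \qed

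\end{document}
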